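# Rogue waves of arbitrary shape emerge from Stokes waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full two-dimensional gravity water wave equations in deep water. Given any continuous envelope on a compact interval, and any Stokes wave of sufficiently small amplitude, we construct an exact solution that converges to the Stokes wave exponentially in $H^k(\mathbb R)$ as $t\to-\infty$ and has that envelope at $t=0$, to any prescribed accuracy. Thus small Stokes waves are nonlinearly unstable under localized perturbations, and the instability produces rogue waves of arbitrarily large relative height. We also justify the nonlinear Schrödinger approximation for every smooth bounded envelope, with no condition at spatial infinity, on every finite interval of slow time.

## 1. Introduction

Let $\eta$ be the surface elevation, $\psi$ the trace of the velocity potential, and $G(\eta)$ the Dirichlet–Neumann operator of $\{y<\eta(x)\}$. With unit gravity, the equations for $u=(\eta,\psi)$ are

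$$\mathcal F(u):=\Big(\eta_t-G(\eta)\psi,\ \ \psi_t+\eta+\tfrac12\psi_x^2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}\Big)=0. \tag{1.1}$$

The Stokes waves are the classical analytic family of $2\pi$-periodic travelling solutions (see [5]):

$$S_\varepsilon=\varepsilon(\cos\theta,\sin\theta)+\tfrac{\varepsilon^2}{2}(\cos2\theta,\sin2\theta)+O(\varepsilon^3),\qquad \theta=x-ct,\quad c=1+\tfrac{\varepsilon^2}2+O(\varepsilon^3). \tag{1.2}$$

Put $X=\varepsilon(x-t/2)$ and $T=\varepsilon^2t$. Zakharov [23] showed formally that a modulated wave $\eta\approx\varepsilon\operatorname{Re}(A(X,T)e^{i\theta})$ obeys the focusing nonlinear Schrödinger equation (NLS)

$$\mathcal N(A):=A_T+\tfrac i8A_{XX}+\tfrac i2(|A|^2-1)A=0. \tag{1.3}$$

The Peregrine and Akhmediev breathers of (1.3) are the standard models of rogue waves, "waves that appear from nowhere" [1]. We ask whether (1.1) itself has such waves, and what they can look like.

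### Previous results

*The NLS approximation.* For decaying envelopes it was justified by Totz and Wu [22] and by Ifrim and Tataru [12], and in finite depth by Düll, Schneider and Wayne [7]. Su [21] treated envelopes in $1+H^s(\mathbb R)$, including the Peregrine breather, up to a time $k_0\varepsilon^{-2}$, where $k_0$ is fixed by the proof. Akhmediev breathers lie outside this class. Schneider and Thorin [19] recently justified them for the cubic Klein–Gordon equation and left water waves open.

*Instability.* Spectral Benjamin–Feir instability in deep water was proved by Nguyen and Strauss [17] and described fully by Berti, Maspero and Ventura [5]. Chen and Su [6] proved nonlinear instability under long-wave *periodic* perturbations, with a departure of a fixed fraction of the amplitude. Localized perturbations were treated for model equations by Jin, Liao and Lin [13]. Shatah and Zeng [20] constructed local unstable manifolds of periodic waves with surface tension; see also [2] for the Dysthe model. A different, probabilistic theory of rogue waves for (1.1) is developed in [4].

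### New results

We write $C^k$ for functions with $k$ bounded continuous derivatives.

**Theorem 1.** *Let $k\ge2$ and $L,\delta>0$, and let $A_*:[-L,L]\to\mathbb C$ be any continuous function. There are $C,\varepsilon_0>0$ and $x_0\in\mathbb R$ such that, for every $0<\varepsilon<\varepsilon_0$, system (1.1) has a solution on $(-\infty,0]\times\mathbb R$ with*

$$\|u(t)-S_\varepsilon(t,\cdot-x_0)\|_{H^k(\mathbb R)}\le C\varepsilon^{1/2}e^{\varepsilon^2t/3}\qquad(t\le0), \tag{1.4}$$

$$\big|\eta(0,x)-\varepsilon\operatorname{Re}\big(A_*(\varepsilon x)e^{ix}\big)\big|\le\delta\varepsilon\qquad(|x|\le L/\varepsilon). \tag{1.5}$$

*There is also a solution satisfying (1.5), and (1.4) with $C^k$ in place of $H^k$, with the following further property. It exists up to a time $T_1\varepsilon^{-2}$, with $T_1>0$ independent of $\varepsilon$, at which its surface is uniformly within $\delta\varepsilon$ of a translate of the Stokes surface.*

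Take $A_*$ to be a large constant and start the solution at a very negative time. This gives:

**Corollary.** *Let $K>1$ and $k\ge2$. Every Stokes wave with $0<\varepsilon<\varepsilon_0(K,k)$ has perturbations, arbitrarily small in $H^k(\mathbb R)$, that evolve into a crest higher than $K\varepsilon$.*

Here $\varepsilon$ stays fixed while the perturbation tends to zero. No approximation theorem on a finite time interval can give such a statement.

**Theorem 2.** *Let $A$ solve (1.3) on $\mathbb R\times[T_0,T_1]$, with all derivatives of order $\ge0$ bounded, and let $k\ge2$. For small $\varepsilon$, system (1.1) has a solution for $T_0\le\varepsilon^2t\le T_1$ with*

$$\|\eta-\varepsilon\operatorname{Re}(Ae^{i\theta})\|_{C^k(\mathbb R)}+\|\psi_x-\varepsilon\operatorname{Re}(Ae^{i\theta})\|_{C^k(\mathbb R)}\le C\varepsilon^2. \tag{1.6}$$

*If $A-1\in C([T_0,T_1];H^\infty)$, one can also arrange $u(t)-S_\varepsilon(t)\in H^k(\mathbb R)$.*

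By Kotani, Wang, Xu and Zhang [14], every smooth datum that is bounded with all its derivatives generates such an $A$ on every compact time interval. We do not use this in the proofs. For the Peregrine breather $A=1-4(1-iT)/(1+8X^2+T^2)$, Theorem 2 gives the whole event: growth, a crest of height $3\varepsilon+O(\varepsilon^2)$, and decay.

Both theorems are existence statements. The data are constructed, the slopes stay small, and we make no claim that these solutions are typical.

### Method

Section 3 builds approximate solutions to all orders in $\varepsilon$. Section 4 corrects them to exact solutions. Section 5 handles infinite negative times by an exact expansion in the unstable modes, in the spirit of Grenier [10], but uniformly in $\varepsilon$. Section 6 proves that the NLS solutions generated by these modes are locally dense among all profiles.

**Notation.** $Y^s$ denotes either $C^s$ or $H^s$, with $s$ an integer and norm $\|\cdot\|_s$. The Hilbert transform $H$ has symbol $-i\operatorname{sgn}\xi$, and $|D|=H\partial_x$. The cutoff $\chi$ is smooth and even, is supported in $[-1,1]$, and equals $1$ on $[-\frac12,\frac12]$.

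We use the modulation space $\mathcal M=M_{\infty,1}(\mathbb R)$. It is a Banach algebra with $C^2\subset\mathcal M\subset C^0$, and $e^{iT\partial_X^2}$ has norm $\lesssim\langle T\rangle^{1/2}$ on it [3].

## 2. The Dirichlet–Neumann operator on bounded functions

Let $\eta$ be small in $C^2$, and let $\phi$ be the bounded harmonic extension of $\psi$ to $\{y<\eta\}$. Then $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$. The maximum principle and local Schauder estimates give

$$\|G(\eta)\psi\|_{C^s}\lesssim\|\psi\|_{C^{s+2}}+\|\eta\|_{C^{s+2}}\|\psi\|_{C^2}. \tag{2.1}$$

Set $B=(G(\eta)\psi+\eta_x\psi_x)/(1+\eta_x^2)$ and $V=\psi_x-\eta_xB$. The shape derivative formula [15] is

$$G'(\eta)[h]\psi=-G(\eta)(hB)-\partial_x(hV). \tag{2.2}$$

It remains valid for bounded functions. Indeed, let $\phi_1$ be the bounded harmonic extension of $-hB$, and extend $\phi$ and $\phi_1$ smoothly across the surface. On $\{y<\eta+\tau h\}$, the function $\phi+\tau\phi_1$ has boundary value $\psi+O(\tau^2)$. Its Laplacian is $O(\tau^2)$ in every $C^s$ and is supported in a horizontal strip. The maximum principle, with a bounded barrier depending only on $y$, and Schauder estimates give (2.2).

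As in [15], formula (2.2) shows that at any $u$ the equation $\mathcal F'(u)(h,w+Bh)=(f_1,f_2)$ is equivalent to

$$h_t+\partial_x(Vh)-G(\eta)w=f_1,\qquad w_t+Vw_x+\mathfrak a h=f_2-Bf_1, \tag{2.3}$$

where $\mathfrak a=1+B_t+VB_x$.

Now take $\psi=\eta$. Then $y-\phi$ is the imaginary part of a conformal map of the fluid onto the lower half-plane. By the Cauchy–Riemann equations, its boundary correspondence $x\mapsto\alpha(x)$ satisfies $\alpha'=1-G(\eta)\eta$. Conformal invariance gives

$$G(\eta)w(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{(w(x)-w(x'))\,\alpha'(x)\alpha'(x')}{(\alpha(x)-\alpha(x'))^2}\,dx'=|D|w+R_\alpha w. \tag{2.4}$$

Here $R_\alpha w(x)=\int(w(x)-w(x'))\rho_\alpha(x,x')\,dx'$, with

$$\rho_\alpha=\frac1\pi\partial_x\partial_{x'}\log\frac{\alpha(x)-\alpha(x')}{x-x'},\qquad |\partial_x^j\rho_\alpha|\lesssim\frac{\|\alpha'-1\|_{C^{j+2}}}{\langle x-x'\rangle^{2}}. \tag{2.5}$$

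Since $\int\rho_\alpha\,dx'=0$, the operator $R_\alpha$ maps $Y^0$ to $Y^s$ with norm $\lesssim\|\eta\|_{C^{s+4}}$. By (2.2), every derivative of $\mathcal F$ is built from $G(\eta)$, differentiations and pointwise operations. Each therefore satisfies tame estimates with a finite loss of derivatives.

## 3. Approximate solutions to all orders

### 3.1 Profiles

Let $I=[T_0,T_1]$ or $I=(-\infty,T_1]$. A *profile* is a function of $(\theta,X,T)\in\mathbb T\times\mathbb R\times I$. On profiles,

$$\partial_x=\partial_\theta+\varepsilon\partial_X,\qquad \partial_t=-c\partial_\theta-\tfrac\varepsilon2\partial_X+\varepsilon^2\partial_T .$$

We let $|D|$ and $G(\eta)$ act along each line $x\mapsto(\theta+x,X+\varepsilon x)$. This defines $\mathcal F$ on profiles exactly.

By (2.4)–(2.5), $G(\eta)$ maps $Y^2(\mathbb T\times\mathbb R)$ to $Y^0$ uniformly in $\varepsilon$. The $\theta$- and $X$-derivatives of $G(\eta)\psi$ are given by (2.2), so uniform bounds hold in all higher norms.

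On $e^{ij\theta}g(X)$ the operator $|D|$ acts as $|j+\varepsilon D_X|$. For $j\ne0$ and smooth $g$, this equals $\operatorname{sgn}(j)(j+\varepsilon D_X)$ up to $O(\varepsilon^\infty)$, because the two symbols agree at frequencies $|\kappa|\le1/\varepsilon$.

Write $\langle f\rangle$ for the mean of a profile in $\theta$. We measure envelopes in $Y^s$. We measure correctors $v=(\eta,\psi)$ and residuals $f=(f_1,f_2)$ in the norms

$$\|v\|_{\mathcal S^s}=\|\eta\|_s+\|\psi-\langle\psi\rangle\|_s+\varepsilon\big\|\big(\partial_X\langle\psi\rangle,\ |D_X|\langle\psi\rangle,\ \varepsilon\langle\psi\rangle\big)\big\|_s,$$

$$\|f\|_{\mathcal R^s}=\|f\|_s+\sup_{0<\ell\le1}\frac{\|\chi(D_X/\ell)\langle f_1\rangle\|_0}{\ell+\varepsilon^2}.$$

The $\mathcal S$-norms control $\eta$, $\psi_x$, $|D|\psi$ and $\varepsilon^2\psi$. If $f_1=\partial_xp+|D|q$, Bernstein's inequality bounds the supremum above by $C\varepsilon(\|p\|_0+\|q\|_0)$.

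We use two conventions, both understood for all $s$ and all $T$-derivatives.

- $O(\varepsilon^j)$ means bounded by $C\varepsilon^j$ in the appropriate norm based on $C^s$.
- $O_\gamma(\varepsilon^j)$ means bounded by $C\varepsilon^je^{\gamma T}$ in the appropriate norm based on $Y^s$.

A map of $(A,v,A_T,v_T)$, acting at fixed $T$, is called *regular* if it has three properties:

1. It commutes with translations in $X$.
2. It and each of its derivatives are bounded on bounded sets in the norms based on $C^s$, uniformly in $\varepsilon$, with a finite loss in $s$.
3. The bounds on derivatives also hold when the output and one direction are measured in the norms based on $H^s$.

### 3.2 Reduction

Define

$$W(A)=(\operatorname{Re},\operatorname{Im})(Ae^{i\theta}),\qquad W_2(A)=\tfrac12(\operatorname{Re},\operatorname{Im})(A^2e^{2i\theta})+\tfrac12\big(0,\operatorname{Re}(A_Xe^{i\theta})\big).$$

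Let $\Pi f=\langle e^{-i\theta}(f_1+if_2)\rangle$, so that $\Pi W(A)=A$. We seek

$$u=u[A,v]:=\varepsilon W(A)+\varepsilon^2W_2(A)+\varepsilon^3v,\qquad \Pi v=0.$$

Let $\mathcal Lu=(\eta_t-|D|\psi,\ \psi_t+\eta)$, and let $\mathcal L_0$ be this operator at $\varepsilon=0$. Put

$$\mathcal L_*v=\mathcal L\langle v\rangle+\mathcal L_0(v-\langle v\rangle).$$

On the $j$-th harmonic, $\mathcal L_0$ is the matrix $\begin{pmatrix}-ij&-|j|\\1&-ij\end{pmatrix}$, whose inverse is $O(1/|j|)$ for $|j|\ge2$. On the harmonics $\pm1$, it sends $\eta+i\psi=ae^{i\theta}+be^{-i\theta}$ to $2ibe^{-i\theta}$. Hence $\Pi\mathcal L_0=0$, and $\mathcal L_0$ is invertible on the mean-free elements of $\ker\Pi$.

**Lemma 3.1.** *There are regular maps $\mathcal E_0,\mathcal E_1,\mathcal E_2$ such that, for $u=u[A,v]$,*

$$\begin{aligned}\mathfrak F_1&:=\varepsilon^{-3}\Pi\mathcal F(u)=\mathcal N(A)+\varepsilon\mathcal E_1(A,v),\\ \mathfrak F_2&:=\varepsilon^{-3}(1-W\Pi)\mathcal F(u)=\mathcal L_*v+\mathcal E_0(A)+\varepsilon\mathcal E_2(A,v).\end{aligned}\tag{3.1}$$

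*The values of $\mathcal E_0$ and $\mathcal E_2$ are measured in $\mathcal R^s$.*

*Proof.* Expand $\mathcal F(u)=\mathcal Lu+\sum_{m=2}^5\mathcal G_m(u)+\mathcal G_{\ge6}(u)$ by homogeneity. Induction using (2.2) gives two facts:

- $\mathcal G_m$ is built from $\eta$, $\psi_x$ and $|D|\psi$ by products, $\partial_x$ and $|D|$.
- Its first component has the form $\partial_xp+|D|q$.

Consequently, the terms of these $\mathcal G_m$ that contain $v$ are $\varepsilon^4$ times regular maps into $\mathcal R^s$. In the plain norms $u=O(\varepsilon)$. So $\mathcal G_{\ge6}$ is of order $\varepsilon^6$ in those norms, and of order $\varepsilon^4$ in $\mathcal R^s$. Also $\mathcal L-\mathcal L_*$ is $\varepsilon$ times a regular map. It remains to treat $v=0$.

Put $\xi=\varepsilon D_X$ and $\mathfrak d=\partial_T-i/2$. The first harmonic of $W+\varepsilon W_2$ is

$$\operatorname{Re}\big[e^{i\theta}\big(A,\,-i(1-\xi/2)A\big)\big].$$

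On it, $\partial_t=-i(1+\xi/2)+\varepsilon^2\mathfrak d+O(\varepsilon^3)$. Applying $\mathcal L$ gives

$$\operatorname{Re}\big[e^{i\theta}\big((\varepsilon^2\mathfrak d-i\xi^2/2)A,\ (\xi^2/4-i\varepsilon^2\mathfrak d)A\big)\big]+O(\varepsilon^3).$$

This is $O(\varepsilon^2)$. Its image under $\Pi$ is $\varepsilon^2(\mathfrak dA+\frac i8A_{XX})+O(\varepsilon^3)$.

Next,

$$\mathcal G_2(u)=\big(\partial_x(\eta\psi_x)+|D|(\eta|D|\psi),\ \tfrac12\psi_x^2-\tfrac12(|D|\psi)^2\big).$$

Thus $\mathcal G_2(W(A))$ has only the harmonics $0,\pm2$, and equals $(0,\frac12\operatorname{Re}(A^2e^{2i\theta}))+O(\varepsilon)$ in $\mathcal R^s$. The second harmonic of $\mathcal L_0W_2$ cancels this term. Hence $\varepsilon^{-3}\mathcal F(u[A,0])$ is regular.

The nonlinear contribution to $\mathfrak F_1$ at order $\varepsilon^0$ is a homogeneous cubic polynomial in $A,\bar A$. By covariance under translations of $\theta$, it is a constant times $|A|^2A$. Substituting the Stokes wave (1.2) shows that the constant is $i/2$. ∎

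By (1.2), $S_\varepsilon=u[A_S,v_S]$, where $A_S=1+O(\varepsilon^2)$ and $v_S=O(1)$ are independent of $X$ and $T$.

### 3.3 Improving the residual

**Lemma 3.2.** *Let $\gamma\ge1$, let $f=O_\gamma(1)$ in $\mathcal R$, and suppose $\Pi f=0$. There is $v=O_\gamma(1)$ in $\mathcal S$ with $\Pi v=0$ and $\mathcal L_*v-f=O_\gamma(\varepsilon)$.*

*Proof.* Only the mean needs attention. Extend $\langle f\rangle$ to all $T\in\mathbb R$ with the same bounds. Replace it by $g=\chi(\varepsilon D_X)\langle f\rangle$, at a cost $O_\gamma(\varepsilon^\infty)$. With $\tau=\varepsilon^2\partial_T-\frac\varepsilon2\partial_X$, the equation $\mathcal L(\eta,\psi)=g$ is solved by

$$\psi=(\tau^2+\varepsilon|D_X|)^{-1}(\tau g_2-g_1),\qquad\eta=g_2-\tau\psi. \tag{3.2}$$

The inverse is a multiplier $m(\kappa,\nu)$ acting on $e^{i\kappa X+\nu T}$, with $\operatorname{Re}\nu=\gamma$.

The symbol $1/m$ is the product of the two factors $\varepsilon^2\nu+i\omega_\pm$, where $\omega_\pm=-\varepsilon\kappa/2\pm\sqrt{\varepsilon|\kappa|}$. For $\varepsilon|\kappa|\le1$ we have $|\omega_\pm|\ge\frac12\sqrt{\varepsilon|\kappa|}$. Each factor has modulus at least $\max(\varepsilon^2\operatorname{Re}\nu,\ |\omega_\pm|-\varepsilon^2|\nu|)$. Therefore

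$$|m|\lesssim\frac{1+|\nu|^2}{\varepsilon(\varepsilon^3+|\kappa|)}. \tag{3.3}$$

Decompose smoothly into the block $|\kappa|\le\ell=\varepsilon^3$ and dyadic blocks $|\kappa|\sim\ell>\varepsilon^3$. On each block, differentiation and (3.3) give

$$|(\ell\partial_\kappa)^i\partial_\nu^jm|\lesssim|\nu|^C/(\varepsilon\ell)\qquad(i,j\le1).$$

After division by $\nu^{C+1}$, which costs finitely many $T$-derivatives, the localized multiplier has a kernel of $L^1$ norm $\lesssim1/(\varepsilon\ell)$. This follows from Cauchy–Schwarz and Plancherel.

By the definition of $\mathcal R$, the block of $\tau g_2-g_1$ has size $\lesssim\ell+\varepsilon^2$. So the blocks of $\tau\psi$, $\varepsilon\psi_X$, $\varepsilon|D_X|\psi$ and $\varepsilon^2\psi$ have size

$$\lesssim\varepsilon(\ell+\varepsilon)\frac{\ell+\varepsilon^2}{\varepsilon\ell}\lesssim\ell+\varepsilon+\frac{\varepsilon^3}{\ell}.$$

The sum over $\varepsilon^3\le\ell\le1$ is bounded. For $\ell>1$, smoothness in $X$ supplies any negative power of $\ell$. ∎

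**Lemma 3.3.** *Let $A=O(1)$. There is $\gamma_1(A)\ge1$ such that, for $\gamma\ge\gamma_1$ and $f=O_\gamma(1)$, the equation $\mathcal N'(A)a=f$ has a solution $a=O_\gamma(1)$.*

*Proof.* Work in $\mathcal M$ or $L^2$, with the weight $e^{\gamma T}$. The free Duhamel operator, started at the left end of $I$, has norm $\lesssim1/\gamma$. For large $\gamma$, a Neumann series solves the equation. Each $\partial_X^ja$ solves the same equation with a source involving lower derivatives, so the same $\gamma$ works for all $j$. The $T$-derivatives are read from the equation. ∎

**Proposition 3.4.** *Let $A=O(1)$ and $\gamma\ge\gamma_1(A)$. Suppose that $A_\varepsilon=A+O(\varepsilon)$ and $v=O(1)$ satisfy*

$$\mathfrak F_1(A_\varepsilon,v)=O_\gamma(\varepsilon),\qquad\mathfrak F_2(A_\varepsilon,v)=O_\gamma(1). \tag{3.4}$$

*For every $N$, one can change $A_\varepsilon$ by $O_\gamma(\varepsilon)$ and $v$ by $O_\gamma(1)$ so that $\mathcal F(u[A_\varepsilon,v])=O_\gamma(\varepsilon^N)$.*

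*Proof.* First correct $v$ by Lemma 3.2. Both residuals become $O_\gamma(\varepsilon)$.

Suppose that both are $O_\gamma(\varepsilon^j)$ with $j\ge1$. Use the two lemmas to solve

$$\mathcal N'(A)a=-\mathfrak F_1,\qquad \mathcal L_*v'=-\mathfrak F_2-\mathcal E_0(A_\varepsilon+a)+\mathcal E_0(A_\varepsilon)+O_\gamma(\varepsilon^{j+1}),$$

with $a,v'=O_\gamma(\varepsilon^j)$. By (3.1), both residuals of $(A_\varepsilon+a,v+v')$ are $O_\gamma(\varepsilon^{j+1})$. ∎

## 4. From approximate to exact solutions

**Proposition 4.1.** *Given $A=O(1)$ and $k$, there are $N(k)$ and $\gamma_2(A,k)$ with the following property. Let $\gamma\ge\gamma_2$ and $u^a=u[A_\varepsilon,v]$, where*

$$A_\varepsilon=A+O(\varepsilon),\qquad v=O(1),\qquad \mathcal F(u^a)=O_\gamma(\varepsilon^N).$$

*For small $\varepsilon$, system (1.1) has a solution for $\varepsilon^2t\in I$ with*

$$\|u(t)-u^a(t)\|_{Y^k(\mathbb R)}\le\varepsilon^2e^{\gamma(\varepsilon^2t-T_1)}.$$

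We now work in the variables $(t,x)$. Restricting a profile to these variables costs at most one derivative and a factor $\varepsilon^{-1/2}$. Put

$$|||r|||_s=\sup_t e^{-\gamma(\varepsilon^2t-T_1)}\sum_{j\le2}\|\partial_t^jr(t)\|_{Y^s(\mathbb R)}.$$

Define $[f]_s$ in the same way, with $j\le1$. The letter $d$ denotes a sufficiently large absolute integer.

### 4.1 The linear estimate

**Lemma 4.2.** *For each $S$ there is $\gamma_2(A,S)$ such that the following holds for $\gamma\ge\gamma_2$ and small $\varepsilon$. If $r$ is smooth in $x$ and $|||r|||_d\le\varepsilon^2$, then $\mathcal F'(u^a+r)z=f$ has a solution with*

$$|||z|||_s\lesssim\varepsilon^{-9}\big([f]_{s+d}+|||r|||_{s+d}[f]_d\big),\qquad s\le S. \tag{4.1}$$

*Proof.* **Step 1: coordinates.** Let $\zeta=\operatorname{Im}(A_\varepsilon e^{i\theta})$, so that $\zeta_{tt}+|D|\zeta=O(\varepsilon)$. For $r=0$, the coefficients in (2.3)–(2.4) satisfy

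$$V=-\varepsilon\zeta_t+O(\varepsilon^2),\qquad\mathfrak a=1-\varepsilon\zeta_x+O(\varepsilon^2),\qquad\alpha'=1-\varepsilon\zeta_x+O(\varepsilon^2).$$

As in Lemma 3.1, $v$ affects these coefficients only at order $\varepsilon^3$. So, once $\varepsilon$ is small, the constants here and below depend only on $A$ and $S$. They do not depend on the bounds for $v$ or for $(A_\varepsilon-A)/\varepsilon$.

Let $\Phi=x-\varepsilon\zeta(t,x)$, and replace $(h,w)$ by $U=(\Phi_x\,h\circ\Phi,\ w\circ\Phi)$. Keeping the names $h$ and $w$, system (2.3) becomes

$$h_t+\partial_x(bh)-|D|w-R_\beta w=F_1,\qquad w_t+bw_x+\tilde{\mathfrak a}h=F_2, \tag{4.2}$$

where

$$b=\frac{V\circ\Phi-\Phi_t}{\Phi_x},\qquad \tilde{\mathfrak a}=\frac{\mathfrak a\circ\Phi}{\Phi_x},\qquad \beta=\alpha\circ\Phi.$$

By the tame estimates of Section 2, for an absolute $d'$,

$$\big\|\big(b,\ \tilde{\mathfrak a}-1,\ \tilde{\mathfrak a}_t,\ \beta_x-1+2\varepsilon\zeta_x\big)\big\|_{C^s}\lesssim\varepsilon^2+|||r|||_{s+d'}. \tag{4.3}$$

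Thus the only perturbation of order $\varepsilon$ left in (4.2) is the smoothing operator $R_\beta$.

**Step 2: the basic energy.** We remove this term by a modified energy, in the spirit of Hunter, Ifrim and Tataru [11]. Let

$$E_0(U)=\int\big(\tilde{\mathfrak a}h^2+w|D|w+\varepsilon^4w^2\big)\,dx,\qquad \|F\|=\|F\|_{L^2\times H^{1/2}}.$$

Recall that

$$\int w|D|w=\frac1{2\pi}\iint\frac{(w(x)-w(x'))^2}{(x-x')^2}\,dx\,dx'. \tag{4.4}$$

Integration by parts in the polarized form of (4.4) gives $|\int bw_x|D|w|\lesssim\|b_x\|_\infty E_0$. By (2.5), (4.3), (4.4) and Cauchy–Schwarz,

$$\|R_\beta w\|_{L^2}\lesssim\varepsilon E_0^{1/2},\qquad \big\|R_\beta w+2\varepsilon\partial_x[\zeta,H]w_x\big\|_{L^2}\lesssim\varepsilon^2E_0^{1/2}.$$

Let $h_+$ and $w_+$ be the positive-frequency parts, and put $Z=|D|w_+$. For real $f,g$ we have $fHg+gHf=4\operatorname{Im}(f_+g_+)$. It follows that

$$\frac{dE_0}{dt}=-16\varepsilon\operatorname{Im}\int\zeta Z|D|h_++O\big(\varepsilon^2E_0+E_0^{1/2}\|F\|\big). \tag{4.5}$$

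If $f$ and $g$ have positive frequencies, then

$$\Big|\int\varphi fg\Big|\lesssim\|\varphi\|_{C^5}\|f\|_{H^{-2}}\|g\|_{H^{-2}}. \tag{4.6}$$

Indeed, the frequency of a product of two Littlewood–Paley pieces is at least comparable to the larger of their two frequencies. Therefore

$$\mathcal C=\int\big(-\zeta Z^2+\tfrac12(|D|\zeta)h_+^2+\zeta_tZh_+\big)\,dx$$

satisfies $|\mathcal C|\lesssim E_0$.

By (4.2), $\partial_th_+=Z$ and $\partial_tZ=-|D|h_+$, up to errors $O(\varepsilon E_0^{1/2}+\|F\|)$ in $H^{-2}$. Also $|D|(h_+^2)=2h_+|D|h_+$. When we differentiate $\mathcal C$, the terms containing $\zeta_t$ cancel, and (4.6) gives

$$\frac{d\mathcal C}{dt}=2\int\zeta Z|D|h_++\int(\zeta_{tt}+|D|\zeta)Zh_++O\big(\varepsilon E_0+E_0^{1/2}\|F\|\big).$$

The second integral is $O(\varepsilon E_0)$. Hence $E=E_0+8\varepsilon\operatorname{Im}\mathcal C$ is equivalent to $E_0$, and

$$\frac d{dt}E^{1/2}\lesssim\varepsilon^2E^{1/2}+\|F\|. \tag{4.7}$$

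**Step 3: localization.** If $Y=H$, put $\varpi=1$. If $Y=C$, put $\varpi=(1+\varepsilon^{12}(x-x_1)^2)^{-3/8}$, with $x_1$ arbitrary.

The function $\varpi U$ solves (4.2) with source $\varpi F$ plus commutators. The transport commutators are multiplication by $b\varpi_x/\varpi=O(\varepsilon^8)$. The operator $[\varpi,|D|+R_\beta]\varpi^{-1}$ has kernel

$$\Big(1-\frac{\varpi(x)}{\varpi(x')}\Big)\Big(\frac1{\pi(x-x')^2}+\rho_\beta\Big).$$

For $|x-x'|\ge1$, this is $O(\varepsilon^{9/2}|x-x'|^{-5/4})$. For $|x-x'|\le1$, it is a truncated Hilbert kernel with coefficient $O(\varepsilon^6)$, plus a term $O(\varepsilon^6)$. So its norm on $L^2$ is $O(\varepsilon^{9/2})$.

Since $\|\varpi w\|_{L^2}\le\varepsilon^{-2}E_0(\varpi U)^{1/2}$, inequality (4.7) holds for $\varpi U$ with source $\varpi F$.

**Step 4: higher derivatives.** Write $\|U\|_{(s)}=\|\varpi U\|_{H^s\times H^{s+1/2}}$ and $U_s=\varpi\partial_x^sU$. Apply $\varpi\partial_x^s$ to (4.2), and move the smoothing term $R_\beta w$ into the source. By Leibniz's rule, interpolation, (2.5), (4.3) and Step 3, the new source is bounded in $L^2\times H^{1/2}$ by a constant times

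$$\varepsilon^2\|U\|_{(s)}+(1+|||r|||_{s+d})\|U\|_{(0)}+\|F\|_{(s)}.$$

Interpolation also gives $\|U\|_{(s)}\lesssim E_0(U_s)^{1/2}+\|U\|_{(0)}$. Without $R_\beta$, the first term of (4.5) is absent. Hence

$$\frac d{dt}E_0(U_s)^{1/2}\lesssim\varepsilon^2E_0(U_s)^{1/2}+(1+|||r|||_{s+d})\|U\|_{(0)}+\|F\|_{(s)}. \tag{4.8}$$

**Step 5: conclusion.** Solve (4.2) with zero data at the left end of the time interval. For truncated sources, existence follows by Friedrichs regularization. Estimates (4.7)–(4.8) let us remove the truncation in $x$ and, when $I$ is unbounded, in $t$.

Choose $\gamma_2$ larger than the finitely many growth constants involved. Each of the two Gronwall integrations costs $\varepsilon^{-2}$, and passing from $E_0^{1/2}$ to $\|U\|_{(0)}$ costs another $\varepsilon^{-2}$. If $Y=C$, we also pay $\|\varpi\|_{L^2}\lesssim\varepsilon^{-3}$, then use Sobolev embedding and take the supremum over $x_1$. Time derivatives are read from the equation. Enlarging $d$ gives (4.1). ∎

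### 4.2 Proof of Proposition 4.1

We use a Nash–Moser iteration. For $|||r|||_{2d}\le\varepsilon^2$, Section 2 gives

$$[\mathcal F(u^a+r)]_s\lesssim1+|||r|||_{s+d},\qquad [\mathcal F^{(j)}(u^a+r)(z,\dots,z)]_d\lesssim|||z|||_{2d}^j\quad(j=1,2).$$

We may assume $k\ge2d$. Set

$$p=4k+4,\qquad S=6d+3+\tfrac32p,\qquad N=10p+1,\qquad \Lambda_j=\varepsilon^{-10(3/2)^j}.$$

Start with $r_0=0$. Solve $\mathcal F'(u^a+r_j)z_j=-\mathcal F(u^a+r_j)$ by Lemma 4.2, and put $r_{j+1}=r_j+\chi(D_x/\Lambda_j)z_j$. Define

$$e_j=[\mathcal F(u^a+r_j)]_d,\qquad n_j=1+|||r_j|||_{S+2d}.$$

Assume inductively that

$$e_j\le\Lambda_j^{-p},\qquad n_j\le\Lambda_j^{4d+2},\qquad|||r_j|||_k\le\sum_{i<j}\Lambda_i^{-1}. \tag{4.9}$$

This holds for $j=0$, and the last sum is always below $\varepsilon^2$.

By (4.1), $|||z_j|||_0\lesssim\varepsilon^{-9}e_j$ and $|||z_j|||_S\lesssim\varepsilon^{-9}n_j$. Since $\varepsilon^{-9}\ll\Lambda_j$, the smoothing inequalities and Taylor's formula give

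$$|||r_{j+1}-r_j|||_k\le\Lambda_j^{k+1}e_j,\qquad n_{j+1}\le\Lambda_j^{2d+1}n_j,$$

$$e_{j+1}\le\tfrac12\big(\Lambda_j^{2d+1-S}n_j+\Lambda_j^{4d+2}e_j^2\big).$$

Because $p\ge8d+4$, these imply (4.9) for $j+1$. Thus $r_j$ converges to some $r$ with $|||r|||_k\le\varepsilon^2$ and $\mathcal F(u^a+r)=0$. ∎

### 4.3 Proof of Theorem 2

On a compact interval the weight $e^{\gamma T}$ is immaterial. The pair $(A_\varepsilon,v)=(A,0)$ satisfies (3.4) with $Y=C$. Propositions 3.4 and 4.1, applied with $k+2$ in place of $k$, give (1.6).

If $A-1\in H^\infty$, start instead from $(A+A_S-1,\,v_S)$. Subtracting $\mathfrak F(A_S,v_S)=0$ shows that (3.4) holds with $Y=H$. The same argument then applies. ∎

## 5. Solutions converging to the Stokes wave

### 5.1 Unstable solutions of NLS

Identify $A$ with $(\operatorname{Re}A,\operatorname{Im}A)\in\mathbb R^2$, and complexify all real multilinear maps. On $ae^{i\kappa X+\nu T}$, with $a\in\mathbb C^2$, the operator $\mathcal N'(1)$ acts by

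$$M(\kappa,\nu)=\begin{pmatrix}\nu&\kappa^2/8\\1-\kappa^2/8&\nu\end{pmatrix},\qquad\det M=\nu^2-\tfrac14+\big(\tfrac{\kappa^2}8-\tfrac12\big)^2.$$

So $M$ is invertible for $\operatorname{Re}\nu>\frac12$. Moreover, $M^{-1}$ is uniformly bounded for $\kappa\in\mathbb R$ and real $\nu\ge\frac45$.

For $0<\kappa^2<8$, the growth rate is $\lambda(\kappa)=\frac{|\kappa|}8\sqrt{8-\kappa^2}$, with null vector $a_1(\kappa)=(1,-8\lambda(\kappa)/\kappa^2)$. Let

$$\mathcal K=\{\kappa:\lambda(\kappa)\ge\tfrac25\}.$$

Let $\sigma$ be a finite complex measure on $\mathcal K$ with $\sigma(-E)=\overline{\sigma(E)}$. Define

$$A_\sigma=1+\sum_{m\ge1}A_m,\qquad A_m=\int_{\mathcal K^m}a_m(\kappa_1,\dots,\kappa_m)\,e^{\sum_j(i\kappa_jX+\lambda(\kappa_j)T)}\,d\sigma^{\otimes m}. \tag{5.1}$$

For $m\ge2$ the kernels are determined by

$$\mathcal N'(1)A_m=-\sum_{l\ge2}\frac1{l!}\sum_{m_1+\dots+m_l=m}\mathcal N^{(l)}(1)[A_{m_1},\dots,A_{m_l}]. \tag{5.2}$$

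Each step inverts $M$ at a real $\nu\ge\frac45$. Thus the $a_m$ are continuous and independent of $\sigma$. Comparison with the power series $y(z)$ solving $y=Cz+C(y^2+y^3)$ gives $|a_m|\le C_1^m$.

Hence (5.1) converges with all derivatives, and solves (1.3), for $T\le T_0$. Here $T_0$ depends only on a bound for the total variation of $\sigma$. If $\sigma$ has a bounded density, Plancherel's theorem shows that $\sum A_m$ also converges in $H^\infty$. In that case the usual energy estimates keep $A_\sigma-1$ in $H^\infty$ for as long as $A_\sigma$ stays bounded.

**Theorem 3.** *Suppose that $A=A_\sigma$ extends to a solution on $(-\infty,T_1]$ that is bounded with all its derivatives. For each $k$ and small $\varepsilon$, system (1.1) has a solution for $t\le T_1\varepsilon^{-2}$ that satisfies (1.6) and*

$$\|u(t)-S_\varepsilon(t)\|_{C^k}\le C\varepsilon e^{\varepsilon^2t/3}.$$

*If $\sigma$ has a bounded density, then also $\|u(t)-S_\varepsilon(t)\|_{H^k}\le C\varepsilon^{1/2}e^{\varepsilon^2t/3}$.*

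To apply Proposition 4.1 we need a residual that decays like $e^{\gamma T}$ with $\gamma$ large. The first terms of (5.1) must therefore be replaced by their exact water wave counterparts.

### 5.2 Exact Bloch waves

Write $U_0=(A_S,v_S)$ and $\mathfrak F=(\mathfrak F_1,\mathfrak F_2)$. The operator $\mathfrak F'(U_0)$ preserves functions of the form $e^{i\kappa X+\nu T}(a,v(\theta))$. For these we use $H^s(\mathbb T)$ norms in $\theta$. The weight on $\langle\psi\rangle$ in $\mathcal S^s$ becomes $\varepsilon(|\kappa|+\varepsilon)$. The weight on $\langle f_1\rangle$ in $\mathcal R^s$ becomes $(|\kappa|+\varepsilon^2)^{-1}$.

**Lemma 5.1.** *Let $(\kappa,\nu)$ range over a bounded subset of $\mathbb R\times\{\operatorname{Re}\nu\ge\frac14\}$. For small $\varepsilon$, the equation $\mathfrak F'(U_0)(a,v)=(f,g)$ on such functions is equivalent to*

$$v=P_1a+P_2g,\qquad\big(M(\kappa,\nu)+\varepsilon P_3\big)a=f+\varepsilon P_4g.$$

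*The operators $P_i$ are bounded uniformly in $\varepsilon$ for each large $s$. They are continuous in $\kappa$ and holomorphic in $\nu$.*

*Proof.* By (3.2), (3.3) and the bound on $\mathcal L_0^{-1}$, the exact inverse $\mathcal L_*^{-1}:\mathcal R^s\to\mathcal S^{s+1}$ is uniformly bounded on $\ker\Pi$.

We claim that, for large $s$, the maps $\mathcal E_1'(U_0)$ and $\mathcal E_2'(U_0)$ are uniformly bounded from $\mathbb C^2\times\mathcal S^{s+1}$ to $\mathbb C^2$ and to $\mathcal R^s$ respectively.

Consider first the blocks whose input is $a$ or $\langle v\rangle$, or whose output is $\mathfrak F_1$ or $\langle\mathfrak F_2\rangle$. For these the claim follows from regularity, since a loss of derivatives is harmless when the input or the output is finite-dimensional.

The remaining block of $\varepsilon\mathcal E_2'(U_0)$ maps mean-free functions to mean-free functions. It is the corresponding block of $\mathcal F'(S_\varepsilon)-\mathcal L_0$. By (2.2)–(2.5), this is a first-order operator with coefficients $O(\varepsilon)$. The claim follows.

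A Neumann series now solves the second equation for $v$ at one large $s$. Differentiating the equation in $\theta$ gives all higher norms without further restriction on $\varepsilon$. Substitute the result into the first equation, using $A_S=1+O(\varepsilon^2)$. ∎

By Rouché's theorem, for $\kappa\in\mathcal K$ the function $\det(M+\varepsilon P_3)$ has a simple zero

$$\lambda_\varepsilon(\kappa)=\lambda(\kappa)+O(\varepsilon).$$

Its null vector, normalized to have first entry $1$, is $a_1(\kappa)+O(\varepsilon)$. This gives an exact unstable mode of the Stokes wave. The mode is continuous in $\kappa$, and is conjugated by $\kappa\mapsto-\kappa$.

### 5.3 Proof of Theorem 3

Take $Y=H$ if $\sigma$ has a bounded density, and $Y=C$ otherwise. Choose $n$ so that $\gamma=(n+1)/3$ exceeds $\gamma_1(A)$ and $\gamma_2(A,k+2)$.

Let $U_1$ be the integral of the exact unstable modes against $\sigma$. For $2\le m\le n$, define $U_m$ by the recursion (5.2), with $\mathfrak F$ and $U_0$ in place of $\mathcal N$ and $1$. Then

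$$U_m=(A_m^\varepsilon,v_m^\varepsilon)=\int_{\mathcal K^m}\big(a^\varepsilon_m,\ b^\varepsilon_m(\theta)\big)\,e^{\sum_j(i\kappa_jX+\lambda_\varepsilon(\kappa_j)T)}\,d\sigma^{\otimes m}.$$

The operators pass under these integrals by (2.4) and Fubini's theorem. For $m\ge2$, the time exponent has real part greater than $\frac23$. So Lemma 5.1 solves the recursion exactly, and by induction

$$a_m^\varepsilon=a_m+O(\varepsilon),\qquad b_m^\varepsilon=O(1)\ \text{in }\mathcal S.$$

The $U_m$ are real by conjugation symmetry. Since $\frac25>\frac13$, we obtain

$$U_m=O_{m/3}(1),\qquad A_m^\varepsilon-A_m=O_{m/3}(\varepsilon). \tag{5.3}$$

When $Y=H$, this uses Plancherel's theorem and the fact that $|\sigma|^{*m}$ has a bounded, compactly supported density.

Let $A_{\rm rem}=A-1-\sum_{m=1}^nA_m$, which is $O_\gamma(1)$. Set

$$(A_\varepsilon,v)=U_0+U_1+\dots+U_n+(A_{\rm rem},0).$$

Then $A_\varepsilon=A+O(\varepsilon)$ and $v=O(1)$.

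To check (3.4), expand (3.1) about $U_0$ by Taylor's formula to order $n$. Give $U_m$ degree $m$, and give $A_{\rm rem}$ degree $n+1$. All terms of degree at most $n$ cancel exactly, and these include all of $\mathcal L_*v$. By regularity and (5.3), the remaining terms from each $\mathcal E_i$ are $O_\gamma(1)$.

By (5.3) again, the remaining terms from $\mathcal N(A_\varepsilon)$ differ by $O_\gamma(\varepsilon)$ from the terms of degree above $n$ in $\mathcal N(A)$. The latter sum to zero, by (5.2) and $\mathcal N(A)=0$. Thus (3.4) holds.

Propositions 3.4 and 4.1 now give an exact solution satisfying (1.6). The profile $u^a-S_\varepsilon$ is $O_{1/3}(\varepsilon)$ in the plain norms. Restricting it to the variables $(t,x)$ gives the two decay estimates. ∎

## 6. Every envelope occurs

### 6.1 Breathers

With $\xi=\sqrt2X$ and $\tau=-T/2$, equation (1.3) becomes $iq_\tau+\frac12q_{\xi\xi}+(|q|^2-1)q=0$. The spatial half of its Lax pair is

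$$\phi_\xi=\begin{pmatrix}\mu&q\\-\bar q&-\mu\end{pmatrix}\phi. \tag{6.1}$$

We use the classical Darboux transformation [16]. If $q$ is a solution and $\phi\ne0$ solves its Lax pair at a real $\mu$, then

$$\tilde q=q+4\mu\,\phi_1\bar\phi_2/|\phi|^2 \tag{6.2}$$

is again a solution. Multiplication by

$$(\mu'+\mu)\,\mathrm{Id}-2\mu\,\phi\phi^*/|\phi|^2 \tag{6.3}$$

takes Lax solutions for $q$ at $\mu'$ to Lax solutions for $\tilde q$ at $\mu'$. This matrix is invertible for $\mu'\ne\pm\mu$. The assertion about (6.1) alone holds for any continuous $q$.

Let $J=\{\mu\in(0,1):\mu\sqrt{1-\mu^2}>\frac25\}$, an open interval. For $q=1$, the time equation of the Lax pair is $\phi_\tau=i\mu\phi_\xi$. The matrix in (6.1) then has eigenvectors $e_\pm=(1,-\mu\pm i\sqrt{1-\mu^2})$. So a Lax solution spans the line through $e_-+ze_+$, where

$$z=z^0e^{i\kappa X+\lambda(\kappa)T},\qquad\kappa=\sqrt{8(1-\mu^2)},\qquad z^0\in\mathbb C\cup\{\infty\}.$$

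For $\mu\in J$, this $\kappa$ lies in the interior of $\mathcal K$.

Apply (6.2) successively with distinct $\mu_1,\dots,\mu_N\in J$. Formulas (6.2)–(6.3) depend only on the lines spanned by the Lax solutions. The result is therefore a solution

$$Q(z(X,T)),\qquad z=(z_1,\dots,z_N),$$

where $Q$ is real-analytic on $(\mathbb C\cup\{\infty\})^N$. When all $z_j^0$ are finite, we call this solution a *breather*. These are the multi-mode Akhmediev breathers.

We have $|Q(0)|=|Q(\infty,\dots,\infty)|=1$. Indeed, in these two cases all the lines are constant eigenlines. Each step then multiplies a unimodular constant by $1-2\mu^2\mp2i\mu\sqrt{1-\mu^2}$, which is unimodular.

### 6.2 Density

The next result is analogous to the density of polynomial loops in loop groups [18]. We give a direct proof.

**Proposition 6.1.** *On any compact interval, the values of breathers at $T=0$ are dense in the continuous complex-valued functions.*

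*Proof.* By translation we may take the interval to be $0\le\xi\le\xi_1$. Let $\mathcal D$ be the closure of these values in $C[0,\xi_1]$.

**Invariance.** The set $\mathcal D$ is invariant under (6.2), for every $\mu\in J$ and every nonzero solution of (6.1). For a breather and a new value of $\mu$, this follows from the invertibility of (6.3). The general case follows because (6.2) is continuous in $(q,\mu,\phi(0))$.

**Tangent directions.** Fix $q\in\mathcal D$ and $\mu\in J$. Let $\phi$ solve (6.1) with $\phi(0)=(1,0)$, and let $\tilde q$ be given by (6.2).

Apply (6.3) with $\mu'=\mu$ to a second solution of (6.1). This shows that $p=(-\bar\phi_2,\bar\phi_1)/|\phi|^2$ solves (6.1) for $\tilde q$ at the same $\mu$. Let $\hat p$ be another solution with $\det(p,\hat p)=1$. Since $\det(p,-\phi)=1$, the vector $\hat p+\phi$ is pointwise a multiple of $p$. So, for small $t\in\mathbb C$, the solution $p+t\hat p$ spans the same line as $p-t\phi+O(|t|^2)$.

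Transforming $\tilde q$ with $p+t\hat p$ gives

$$q-4\mu\big(t\phi_1^2-\bar t\,\bar\phi_2^{\,2}\big)+O(|t|^2)\in\mathcal D.$$

The error is locally uniform in $q$, and $\phi$ depends continuously on $q$. We may therefore compose finitely many such moves. Let $\mathcal T_q$ be the real span of the functions $t\phi_1^2-\bar t\bar\phi_2^{\,2}$, over $t\in\mathbb C$ and $\mu\in J$. For each $f\in\mathcal T_q$, the set $\mathcal D$ contains points $q+sf+o(s)$ as $s\downarrow0$.

**The space $\mathcal T_q$ is dense.** Suppose that a complex measure $m$ satisfies $\operatorname{Re}\int f\,dm=0$ for all $f\in\mathcal T_q$. Then

$$\int\phi_1^2\,dm-\int\phi_2^2\,d\bar m=0 \tag{6.4}$$

for $\mu\in J$. By analyticity, (6.4) holds for all $\mu\in\mathbb C$.

The classical triangular representation [9] is

$$\phi(\xi)=e^{\mu\xi}(1,0)+\int_{-\xi}^\xi K(\xi,y)e^{\mu y}\,dy,$$

with $K$ bounded and independent of $\mu$. Squaring gives bounded kernels $k_1,k_2$ with

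$$\phi_1^2=e^{2\mu\xi}+\int_{-\xi}^\xi k_1(\xi,y)e^{2\mu y}dy,\qquad\phi_2^2=\int_{-\xi}^\xi k_2(\xi,y)e^{2\mu y}dy.$$

Insert these into (6.4) and use uniqueness of the Fourier transform. We find that $m$ has a bounded density $g$, and that $|g(y)|\le C\int_y^{\xi_1}|g|$. Gronwall's inequality gives $g=0$. By the Hahn–Banach theorem, $\mathcal T_q$ is dense.

**Conclusion.** Let $q_*$ be continuous. Ekeland's variational principle [8] gives $q\in\mathcal D$ such that

$$\|q'-q_*\|\ge\|q-q_*\|-\tfrac12\|q'-q\|\qquad\text{for all }q'\in\mathcal D.$$

Suppose that $\Delta=\|q-q_*\|>0$. Choose $f\in\mathcal T_q$ within $\Delta/4$ of $q_*-q$, and take $q'=q+sf+o(s)$ in $\mathcal D$. The left side is at most $\Delta-\frac34s\Delta+o(s)$. The right side is at least $\Delta-\frac58s\Delta+o(s)$. This is impossible for small $s$, so $q_*\in\mathcal D$. ∎

### 6.3 Localization

**Lemma 6.2.** *Every normalized breather $Q(z)/Q(0)$ equals $A_\sigma$ for an atomic measure $\sigma$. There are measures $\sigma_R$ with bounded densities such that, for large $R$, the solution $A_{\sigma_R}$ extends to $T\le0$ and is bounded there with all its derivatives. Moreover, $A_{\sigma_R}(\cdot,0)\to A_\sigma(\cdot,0)$ locally uniformly as $R\to\infty$.*

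*Proof.* For very negative $T$, expand $Q(\varrho z)/Q(0)$ in the real parameter $\varrho\in[-1,1]$. This function solves (1.3) for each $\varrho$.

Its linear term solves the linearized equation, so it equals $A_1$ for some $\sigma$ carried by the points $\pm\kappa_j$. Its higher terms are finite sums of exponentials with $\nu\ge\frac45$, and they satisfy (5.2). Since $M$ is invertible there,

$$Q(\varrho z)/Q(0)=1+\sum_{m\ge1}\varrho^mA_m[\sigma]. \tag{6.5}$$

Let $\hat g\ge0$ be smooth, even and compactly supported, with integral $1$. Put

$$g(X)=\int e^{i\kappa X}\hat g(\kappa)\,d\kappa,\qquad \sigma_R=\sigma*R\hat g(R\,\cdot).$$

For large $R$, the measure $\sigma_R$ is supported in $\mathcal K$, and its total variation is at most that of $\sigma$. So there is $T_0<0$ at which the series (5.1) converges uniformly in $R$.

Continuity of $a_m$ and $\lambda$ gives

$$A_m[\sigma_R]-g(X/R)^mA_m[\sigma]\to0\quad\text{in }C^2\text{ at }T=T_0.$$

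Define $\tilde A_R=Q(g(X/R)z)/Q(0)$. By (6.5) and dominated convergence, $A_{\sigma_R}-\tilde A_R\to0$ in $C^2$ at $T_0$.

On $[T_0,0]$, the functions $\tilde A_R$ are uniformly bounded with all their derivatives. Also $\mathcal N(\tilde A_R)=O(1/R)$ in $C^2$, because only terms in which $g(X/R)$ is differentiated survive.

Duhamel's formula and Gronwall's inequality in the algebra $\mathcal M$ now show that $A_{\sigma_R}$ exists up to $T=0$ for large $R$, and that $A_{\sigma_R}-\tilde A_R\to0$ uniformly on $\mathbb R\times[T_0,0]$. Higher regularity persists as in Section 5.1. Finally, $g(X/R)\to1$ locally uniformly. ∎

### 6.4 Proof of Theorem 1

By Proposition 6.1, choose a breather with $|Q(z(X,0))-A_*(X)|<\delta/4$ on $[-L,L]$. Write $Q(0)=e^{-ix_0}$. By Lemma 6.2, choose $R$ so that

$$|e^{-ix_0}A_{\sigma_R}(X,0)-A_*(X)|<\delta/2\qquad(|X|\le L).$$

Apply Theorem 3 to $A_{\sigma_R}$ with $T_1=0$, and translate the resulting solution by $x_0$. It satisfies (1.4). By (1.6),

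$$\eta(0,x)=\varepsilon\operatorname{Re}\big(e^{-ix_0}A_{\sigma_R}(\varepsilon x,0)e^{ix}\big)+O(\varepsilon^2),$$

which gives (1.5) for small $\varepsilon$.

For the last assertion, we may assume by continuity that every $z_j^0$ is nonzero. Then $Q(z(X,T))$ tends uniformly to the unimodular constant $Q(\infty,\dots,\infty)$ as $T\to+\infty$. Choose $T_1>0$ so that the difference is below $\delta/2$ at $T_1$. Apply Theorem 3 to $Q(z)/Q(0)$ on $(-\infty,T_1]$, and translate by $x_0$. The conclusion follows from (1.2) and (1.6). ∎

## References

1. N. Akhmediev, A. Ankiewicz, M. Taki, *Waves that appear from nowhere and disappear without a trace*, Phys. Lett. A 373 (2009).
2. D. Andrade, *The Akhmediev breather for the Dysthe equation and the unstable manifold of the Stokes wave*, arXiv:2611.19707.
3. Á. Bényi, K. Gröchenig, K. Okoudjou, L. Rogers, *Unimodular Fourier multipliers for modulation spaces*, J. Funct. Anal. 246 (2007).
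4. M. Berti, R. Grande, A. Maspero, G. Staffilani, *Rogue waves and large deviations for 2D pure gravity deep water waves*, arXiv:2510.15159.
5. M. Berti, A. Maspero, P. Ventura, *Full description of Benjamin–Feir instability of Stokes waves in deep water*, Invent. Math. 230 (2022).
6. G. Chen, Q. Su, *Nonlinear modulational instability of the Stokes waves in 2D full water waves*, Comm. Math. Phys. 402 (2023); arXiv:2012.15071.
7. W.-P. Düll, G. Schneider, C. E. Wayne, *Justification of the nonlinear Schrödinger equation for the evolution of gravity driven 2D surface water waves in a canal of finite depth*, Arch. Ration. Mech. Anal. 220 (2016).
8. I. Ekeland, *On the variational principle*, J. Math. Anal. Appl. 47 (1974).
9. L. Faddeev, L. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, 1987, Part I, Chapter I.
10. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
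11. J. Hunter, M. Ifrim, D. Tataru, *Two dimensional water waves in holomorphic coordinates*, Comm. Math. Phys. 346 (2016).
12. M. Ifrim, D. Tataru, *The NLS approximation for two dimensional deep gravity waves*, Sci. China Math. 62 (2019).
13. J. Jin, S. Liao, Z. Lin, *Nonlinear modulational instability of dispersive PDE models*, Arch. Ration. Mech. Anal. 231 (2019).
14. S. Kotani, Y. Wang, J. Xu, S. Zhang, *Global flows for the cubic nonlinear Schrödinger equation without decay assumptions*, arXiv:2609.23324.
15. D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).
16. V. Matveev, M. Salle, *Darboux Transformations and Solitons*, Springer, 1991.
17. H. Q. Nguyen, W. Strauss, *Proof of modulational instability of Stokes waves in deep water*, Comm. Pure Appl. Math. 76 (2023).
18. A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.
19. G. Schneider, N. Thorin, *About the occurrence of Akhmediev breathers in dispersive systems*, arXiv:2611.24514.
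20. J. Shatah, C. Zeng, *Invariant manifolds for capillary waves and a class of quasilinear PDEs*, arXiv:2602.17844.
21. Q. Su, *Justification of Peregrine soliton from full water waves*, arXiv preprint (2019); published as *Partial justification of the Peregrine soliton from the 2D full water waves*, Arch. Ration. Mech. Anal. 237 (2020).
22. N. Totz, S. Wu, *A rigorous justification of the modulation approximation to the 2D full water wave problem*, Comm. Math. Phys. 310 (2012).
23. V. E. Zakharov, *Stability of periodic waves of finite amplitude on the surface of a deep fluid*, J. Appl. Mech. Tech. Phys. 9 (1968).
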